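\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{evolutionIntro}{Theorem \ref{evolutionThm}}
\newtheorem*{fgIntro}{Theorem \ref{fgThm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Kh}{\operatorname{Kh}}
\newcommand{\Tr}{\operatorname{Tr}}

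\begin{document}

\title{Linear recurrences for the Khovanov homology of twist families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that when full twists are added to $n$ strands of any link, the
Poincar\'e polynomial of Khovanov homology eventually satisfies an explicit
linear recurrence of order $\lfloor n/2\rfloor+1$. This holds over every field
and for the integral torsion, whose exponent stays bounded. In particular the
Khovanov polynomials of the $n$-strand torus links have a rational generating
function. The proof shows that the homologies in a twist family form a finitely
generated module over an integral polynomial ring.
\end{abstract}

\maketitle

\section{Introduction}

The Jones polynomial responds to twisting in a simple way. Let $L$ be an
oriented link diagram, choose a box crossed by $n$ parallel strands with any
orientations, and let $L_m$ be the result of inserting $m\in\Z$ right-handed
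full twists in the box. The Jones polynomials of the $L_m$ form a linear
combination of $\lfloor n/2\rfloor+1$ geometric sequences, one for each
eigenvalue of the full twist. This is the basis of the Rosso--Jones formula for
torus knots \cite{RJ} and of the work of Champanerkar and Kofman on twisting
\cite{CKo}.

The assumption that homological invariants behave in the same way is known as
the \emph{evolution method} \cite{DMMSS}, and it has been used to predict many
formulas. Anokhina and Morozov \cite{AM} asked whether the Poincar\'e
polynomials of Khovanov and Khovanov--Rozansky homology really obey evolution.
Their computations, and those in \cite{AMP}, indicate that such formulas hold
in large ranges of the twist parameters but can jump between ranges. The
difficulty is that a Poincar\'e polynomial is not additive in exact sequences.
Exact formulas are known for torus links on two and three strands
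\cite{Kh,Tu}, and infinitely many groups are known on four strands \cite{Ke}.
For general $n$, the theorems of Sto\v si\'c, Rozansky and Willis
\cite{St,Ro1,Ro2,Wi} show that the homology stabilizes near its two ends. They
do not describe the degrees in between.

We answer the question for Khovanov homology, for all links, all $n$ and all
coefficients. Let $w$ be the algebraic number of strands in the box, and put
\begin{equation}\label{LambdaEq}
\Lambda_d=(tq)^{(w^2-d^2)/2}\,q^{w^2-d},\qquad d=n,n-2,\dots,\quad d\geq0.
\end{equation}
If $G$ is $\Z$ or a cyclic group of prime power order, let $P_G(L)$ be the
polynomial in which the coefficient of $t^iq^j$ counts the summands $G$ of
$\Kh^{i,j}(L;\Z)$. If $G$ is a field, let $P_G(L)$ be the Poincar\'e polynomial
of $\Kh(L;G)$. We always distinguish the group $\Z/p$ from the field $\F_p$.

\begin{evolutionIntro}
A single positive integer annihilates the torsion of $\Kh(L_m;\Z)$ for all
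$m\in\Z$. There are an integer $m_0$, independent of $G$, and rational
functions $c^\pm_{G,d}\in\Q(t,q)$ such that
\[
P_G(L_m)=\sum_d c^{\pm}_{G,d}\,\Lambda_d^m\qquad\text{whenever }\pm m\geq m_0.
\]
\end{evolutionIntro}

No $\Lambda_d$ can be omitted in general, and the restriction to large $|m|$ is
necessary. We do not give a bound for $m_0$. For torus links the theorem shows
that $\sum_{m\geq0}P_G(T(n,m))z^m$ is a rational function for every $n$.
Torsion of every order occurs in Khovanov homology \cite{Tor}, but only
finitely many orders occur among the torus links on $n$ strands.

The recurrence comes from a module structure, which exists for several twist
regions at once.

\begin{fgIntro}
Let $L_{-m_1,\dots,-m_s}$ be obtained from $L$ by inserting left-handed full
twists in $s$ disjoint boxes, crossed by $n_1,\dots,n_s$ strands. Then
\[
\bigoplus_{m_1,\dots,m_s\geq0}\Kh(L_{-m_1,\dots,-m_s};\Z)
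\]
is a finitely generated graded module over a polynomial ring over $\Z$ with
$\lfloor n_p/2\rfloor+1$ variables for the $p$-th box. Each of these variables
raises $m_p$ by one, and their bidegrees are the $\Lambda_d^{-1}$ for that box.
\end{fgIntro}

Inverting one variable gives a stable homology group. Over a field, the
coefficients $c^-_{G,d}$ are the Poincar\'e series of these groups (Theorem
\ref{coefficientThm}), so we obtain a formula of Rosso--Jones type for
Poincar\'e polynomials. We also prove a recurrence for $\mathfrak{sl}_N$
homology over $\C$ when the strands are coherently oriented (Theorem
\ref{KRthm}).

The variables are \emph{eigenmaps} of the full twist in the sense of Elias and
Hogancamp, who constructed such maps for Soergel bimodules in characteristic
zero \cite{EH1}. The idea of viewing a twist family as a module over a graded
ring is due to Gorsky, Negu\c t and Rasmussen \cite{GNR}, and Hogancamp proved
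finite generation for the homology of an infinite twist \cite{Ho2}. Most of our
work goes into constructing the eigenmaps over $\Z$, directly in Bar-Natan's
category. We find them by expressing morphism spaces as homologies of closures
\cite{Ho1}, and applying the skein induction used by Sto\v si\'c \cite{St2}
and Ren \cite{Re} for torus links.

\textbf{Organization of the paper.} Section \ref{preSection} recalls the
situation for the Jones polynomial. Section \ref{catSection} fixes conventions
for the categorified full twist. Section \ref{homSection} proves a vanishing
result for morphisms into it, and section \ref{eigenSection} uses this to
construct the eigenmaps. The applications to links are in section
\ref{familySection}. The appendix (section \ref{appendixSection}) contains two
general finiteness statements.

\section{Twisting before categorification}\label{preSection}

The \emph{through degree} of a crossingless tangle is the number of its arcs
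which join the top to the bottom. The Temperley--Lieb algebra on $n$ strands is
filtered by the ideals $I_k$ spanned by diagrams of through degree at most
$n-2k$. A cup can be pulled through a full twist, so the full twist $f$ acts on
$I_k/I_{k+1}$ by a scalar $\kappa_k$. Therefore
\begin{equation}\label{minimalPolyEq}
\prod_{0\leq k\leq n/2}(f-\kappa_k)=0,
\end{equation}
and the Jones polynomials of a twist family satisfy a linear recurrence for all
$m\in\Z$. Its roots are the values of the $\Lambda_d$ at $t=-1$, which are
distinct.

For the links $T(n,nm)$, the coefficient of the root indexed by $d$ is a
positive multiple of the quantum integer $[d+1]$ \cite{RJ}. So every
$\Lambda_d$ is needed in Theorem \ref{evolutionThm}. The next example shows why
that theorem is limited to large $|m|$.

\begin{example}\label{twoStrandExample}
Put $B=(t^2q^3+t^3q^7)/(1-t^2q^4)$. By \cite{Kh}, for $m\geq0$ we have
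\[
P_\Q(T(2,2m+1))=(q^{-1}+q+B)\,(q^2)^m-B\,(t^2q^6)^m .
\]
At $m=-1$ the right side is $q^{-1}-tq$, while the left side is $q^{-1}+q$.
\end{example}

\section{The categorified full twist}\label{catSection}

This section collects standard facts about Bar-Natan's category \cite{BN}.

\subsection{Tangle categories}
We use crossingless tangles and $\Z$-linear combinations of dotted cobordisms.
A sphere equals $0$, a sphere with one dot equals $1$, two dots on a component
give $0$, and a neck equals the sum of the two ways to cut it and dot one side.
A cobordism $\Sigma:D\to D'$ between tangles with $2p$ endpoints has degree
$e=p-\chi(\Sigma)+2\#\{\text{dots}\}$. It is a degree zero morphism
$v^eD\to D'$, where $v$ is the grading shift. A circle is isomorphic to
$v\emptyset\oplus v^{-1}\emptyset$. Khovanov's variable is $q=v^{-1}$.

Let $\K^n_m$ be the bounded homotopy category for tangles with $n$ top and $m$
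bottom endpoints, and put $\K_n=\K^n_n$. We write $XY$ or $X\otimes Y$ for $X$
stacked on top of $Y$, and $1$ for the identity tangle. The name of an object
also stands for its identity morphism. The shift $t$ raises homological degree
by one. We let $\Hom(X,Y)$ be the bigraded group whose part of degree $t^av^b$
consists of the homotopy classes of degree zero chain maps $t^av^bX\to Y$.

\begin{notation}
Put $\tau=t^{-1}v$. In sections \ref{homSection} and \ref{eigenSection},
\emph{bidegree $(i,j)$} means degree $\tau^iv^j$. The homological degree is
then $-i$, and a connecting homomorphism takes bidegree $(i,j)$ to
$(i-1,j+1)$.

Let $c_a\in\K^n_{n-2}$ be the cup which joins the top points $a$ and $a+1$. Let
$\bar c_a$ be its reflection, and $U_a=c_a\bar c_a$. We write
$\eta_a:1\to U_a$ and $\epsilon_a:U_a\to1$ for the saddles, and $x:c_a\to c_a$
for the dot on the cup.
\end{notation}

\subsection{Duality}
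For $X\in\K_n$ put $H(X)=\Hom(1,X)$. The duality isomorphism expresses this
group in terms of the closure $\Tr X$ (see \cite[section 4]{Ho1}):
\begin{equation}\label{traceEq}
H(X)\cong v^n\Hom(\emptyset,\Tr X).
\end{equation}

\begin{lemma}\label{dualityLemma}
\begin{enumerate}
\item If $X\in\K^n_m$ and $Y\in\K^m_n$, then $H(XY)\cong v^{n-m}H(YX)$.
\item If $Z\in\K^n_{n-2}$, then $g\mapsto(g\otimes\bar c_a)\circ\eta_a$ is an
isomorphism $\Hom(c_a,Z)\cong v^{-1}H(Z\bar c_a)$.
\item If $W\in\K_{n-2}$, then $(f,g)\mapsto c_a\otimes f+x\otimes g$ is an
isomorphism $H(W)\oplus v^2H(W)\cong\Hom(c_a,c_aW)$.
\item If $|a-b|=1$, the part of $\Hom(c_a,c_b)$ of degree $v$ is infinite
cyclic, generated by the saddle.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{traceEq}. Two diagrams with the same endpoints
glue to a collection of circles. The morphisms between them have a basis given
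by filling each circle with a disk carrying at most one dot. When $Z$ and $W$
are diagrams, the maps in (2) and (3) take these bases bijectively to bases.
They are natural, so they are isomorphisms for complexes too. In (4), the
saddle is the basis element without dots.
\end{proof}

\subsection{Braids}
Define
\[
\sigma_a=\big(vU_a\xrightarrow{\ \epsilon_a\ }\underline1\big),\qquad
\sigma_a^{-1}=\big(\underline1\xrightarrow{\ \eta_a\ }v^{-1}U_a\big),
\]
with the underlined terms in homological degree zero. Thus $\sigma_a$ is the
left-handed crossing. There are exact triangles
\begin{equation}\label{skeinEq}
1\to\sigma_a\to\tau U_a,\qquad\qquad
\sigma_a^{-1}\to1\xrightarrow{\ \eta_a\ }v^{-1}U_a .
\end{equation}
The complex of an oriented tangle is an isotopy invariant if we use $v\sigma_a$
when the two strands point the same way, $(\tau v)^{-1}\sigma_a$ when they do
not, and the inverse shifts for $\sigma_a^{-1}$. In particular the $\sigma_a$
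are invertible and satisfy the braid relations in $\K_n$. Closing one strand of
$\sigma_a^{\pm1}$ gives the identity shifted by $v^{\mp1}$.

Moving a dot along a strand past a crossing changes its homotopy class by the
sign $-1$. The homotopy is the reverse saddle at that crossing; see \cite{BS}.

\begin{definition}
Let $F_n=(\sigma_1\cdots\sigma_{n-1})^n$, with $F_0$ and $F_1$ the identity.
This complex lies in non-positive homological degrees. Let $\iota:1\to F_n$ be
the inclusion of its term of degree zero. For $0\leq k\leq n/2$ put
\[
e_n(k)=2k(n-k),\qquad\lambda_{n,k}=\tau^{e_n(k)}v^{2k},\qquad
\mu_n=\tau^{2n-2}v^2 .
\]
\end{definition}

For $1\leq k\leq n/2$ we have
\begin{equation}\label{eEq}
e_n(k)=e_{n-2}(k-1)+2n-2,\qquad e_n(k)\geq e_n(k-1)+2 .
\end{equation}
The first equation says that $\lambda_{n,k}=\mu_n\lambda_{n-2,k-1}$.

If the algebraic number of strands is $w$, then $(n^2-w^2)/2$ of the $n(n-1)$
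crossings of the twist are between oppositely oriented strands. The invariant
of the oriented left-handed twist is therefore
\begin{equation}\label{normalizationEq}
\tau^{(w^2-n^2)/2}\,v^{w^2-n}\,F_n .
\end{equation}
Pulling a cup through the twist does not change $w$. So there are homotopy
equivalences
\begin{equation}\label{cupEq}
\theta_a:F_nc_a\xrightarrow{\ \simeq\ }\mu_n\,c_aF_{n-2},
\end{equation}
which we fix from now on.

\begin{lemma}\label{iotaLemma}
For $p\geq1$, the part of $H(F_n^p)$ of bidegree $(0,0)$ is infinite cyclic,
generated by $\iota^{\otimes p}$.
\end{lemma}

\begin{proof}
A resolution with $r\geq1$ turnbacks has shift $v^r$, and its closure has at
most $n+r-2$ circles. By \eqref{traceEq} it contributes only in $v$-degrees at
least $2$. In $v$-degree zero, the only generator is the identity of the
identity resolution.
\end{proof}

\section{Morphisms into the full twist}\label{homSection}

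The goal of this section is Proposition \ref{vanishingProp}, which will remove
the obstructions to constructing eigenmaps. The induction follows Sto\v si\'c
\cite{St2} and Ren \cite{Re}. Ren proves closely related statements about the
extremal homology of the positive torus links $T(n,n)$. We give a complete
argument in the integral form that we need.

\subsection{Exact sequences}
For $0\leq b\leq n-1$ put $\gamma_b=\sigma_1\cdots\sigma_b$ and
$\gamma_{-b}=\sigma_1^{-1}\cdots\sigma_b^{-1}$. Define
\[
H(n,b)=H(F_n\gamma_b)\quad\text{for }|b|\leq n-1,\qquad H(0,0)=\Z .
\]

\begin{lemma}\label{sequencesLemma}
Let $n\geq2$. Then $H(n,1-n)\cong H(n-1,n-2)$. For $2\leq b\leq n-1$ there are
long exact sequences with consecutive terms
\begin{align}
H(n,-b)&\to H(n,1-b)\to v^2\mu_nH(n-2,2-b),\label{seqA}\\
H(n,b-1)&\to H(n,b)\to\tau v\mu_nH(n-2,b-2).\label{seqB}
\end{align}
There are also long exact sequences with consecutive terms
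\begin{align}
H(n,-1)&\to H(n,0)\to(1+v^2)\mu_nH(n-2,0),\label{seqC}\\
H(n,0)&\to H(n,1)\to\tau v(1+v^2)\mu_nH(n-2,0).\label{seqD}
\end{align}
\end{lemma}

\begin{proof}
In the braid group, $F_n$ is central and
$F_n=\sigma_{n-1}\cdots\sigma_1\sigma_1\cdots\sigma_{n-1}F_{n-1}$. Hence
$F_n\gamma_{1-n}\simeq\gamma_{n-1}F_{n-1}$. Closing the last strand gives
$v^{-1}\gamma_{n-2}F_{n-1}$, and the first claim follows from \eqref{traceEq}.

By Lemma \ref{dualityLemma}(1) and \eqref{cupEq}, for $b\geq1$ we have
\[
H(F_n\gamma_{\pm(b-1)}U_b)\cong
v^2\mu_n\,H(\bar c_b\,\gamma_{\pm(b-1)}\,c_b\,F_{n-2}).
\]
The complex $\bar c_b\gamma_{\pm(b-1)}c_b$ is equivalent to
$v^{\mp1}\gamma_{\pm(b-2)}$ if $b\geq2$, and to $(v+v^{-1})1$ if $b=1$. Now
apply \eqref{skeinEq} to the last crossing of $\gamma_{\pm b}$.
\end{proof}

\begin{lemma}\label{supportLemma}
Suppose that $H(n,b)$ is nonzero in bidegree $(i,j)$. Then there is an integer
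$r$ with $0\leq2r\leq\min(n,j)$ such that $i\leq e_n(r)$ if $b\leq0$, and
$i\leq e_n(r)+r$ if $b>0$.
\end{lemma}

\begin{proof}
For $n\leq1$ we may take $r=0$. We use induction on $n$, and for fixed $n$
increasing induction on $b$. The case $b=1-n$ follows from the isomorphism in
Lemma \ref{sequencesLemma}, since $e_{n-1}(r)+r=e_n(r)-r$.

For larger $b$, consider the sequence with middle term $H(n,b)$. The assertion
for its first term $H(n,b-1)$ is at least as strong as the one we want. Its
third term consists of shifted copies of a group $H(n-2,b')$, and each shift
raises $j$ by at least $2$. If $b\leq0$, then $b'\leq0$ and $i$ is raised by
$2n-2$. If $b>0$, then $i$ is raised by $2n-1$. In both cases \eqref{eEq} shows
that if $r'$ works for $H(n-2,b')$, then $r'+1$ works for $H(n,b)$.
\end{proof}

\subsection{A connecting homomorphism}
One group that we need lies within the bounds of Lemma \ref{supportLemma}. It
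vanishes because a connecting homomorphism is injective.

\begin{lemma}\label{cartanLemma}
For $m\geq1$, the group $H(m,m-1)$ is zero in bidegree $(2m-1,3)$.
\end{lemma}

\begin{proof}
This is clear for $m=1$. Let $m\geq2$, and write $F=F_m$, $F'=F_{m-2}$ and
$\mu=\mu_m$. The term of $\gamma_{m-1}$ in homological degree $-p$ is a sum of
shifted diagrams $U_{a_1}\cdots U_{a_p}$. By \eqref{cupEq}, for $p\geq1$ it
contributes to $H(F\gamma_{m-1})$ only in bidegrees with $i\geq2m-2+p$. So the
terms with $p\geq2$ do not contribute in bidegree $(2m-1,3)$. Neither does the
term with $p=0$, by Lemma \ref{supportLemma}.

For $p=1$, Lemma \ref{dualityLemma}(2),(3) and $\theta_a$ give
\begin{equation}\label{splitEq}
H(FU_a)\cong v\mu H(F')\oplus v^3\mu H(F').
\end{equation}
Let $y_a$ and $y_a'$ correspond to $\iota$ in the first and second summands:
\[
y_a=(\theta_a^{-1}\otimes\bar c_a)(c_a\otimes\iota\otimes\bar c_a)\,\eta_a,
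\qquad
y'_a=(\theta_a^{-1}\otimes\bar c_a)(x\otimes\iota\otimes\bar c_a)\,\eta_a .
\]
By Lemmas \ref{iotaLemma} and \ref{supportLemma}, $y_a$ generates the part of
$\tau H(FU_a)$ of bidegree $(2m-1,3)$. The connecting homomorphism sends it to
$\pm(F\otimes\epsilon_a)y_a\in H(F)$. It is therefore enough to show that these
$m-1$ classes are linearly independent.

The class $(F\otimes\eta_b\epsilon_a)y_a\in H(FU_b)$ has degree $v^3\mu$. Its
component in the second summand of \eqref{splitEq} is $A_{ba}y_b'$ for an
integer $A_{ba}$. We show that the matrix $A$ is nonsingular.

Suppose $|a-b|\geq2$, so that $m\geq4$. Then $\eta_b\epsilon_a$ factors through
$U_aU_b$. By two applications of \eqref{cupEq}, $H(FU_aU_b)$ is supported where
$i\geq4m-8>2m-2$. Hence $A_{ba}=0$.

Suppose $a=b$. By neck cutting, $\eta_a\epsilon_a$ is the sum of a dot on the
cup and a dot on the cap. A dot on the cup of $Fc_a$ passes $2(m-1)$ crossings
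on its way to the top endpoint $a$. It is therefore homotopic to the dot at
that endpoint, which commutes with $\theta_a$. So
$\theta_a(F\otimes x)=(x\otimes F')\theta_a$. The cup and the cap lie on the
same component of $\eta_a$, so each of the two dots takes $y_a$ to $y_a'$. Hence
$A_{aa}=2$.

Suppose $|a-b|=1$. Let $s:c_a\to c_b$ and $\bar s:\bar c_a\to\bar c_b$ be the
saddles. Then $\eta_b\epsilon_a=s\otimes\bar s$, since both are unions of
undotted disks with the same boundary. Tensoring with $F$ or $F'$ is an
equivalence. By Lemma \ref{dualityLemma}(4), the maps
$\theta_b(F\otimes s)\theta_a^{-1}$ and $s\otimes F'$ generate the same
infinite cyclic group, so they agree up to sign. It follows that
\[
(F\otimes\eta_b\epsilon_a)y_a=\pm(\theta_b^{-1}\otimes\bar c_b)
(c_b\otimes\iota\otimes\bar c_b)\,\eta_b\,\epsilon_a\eta_a .
\]
Here $\epsilon_a\eta_a$ is the sum of the dots on strands $a$ and $a+1$. One of
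these strands meets the saddle $\eta_b$, and its dot contributes $y_b'$. The
other is a through strand of $U_b$, and its dot contributes to the first
summand of \eqref{splitEq}. Hence $A_{ba}=\pm1$.

The leading principal minors of $A$ satisfy $D_0=1$, $D_1=2$ and
$D_p=2D_{p-1}\pm D_{p-2}$. By induction they are strictly increasing, so
$\det A\neq0$.
\end{proof}

\begin{proposition}\label{vanishingProp}
Let $1\leq k\leq n/2$ and $e=e_n(k)$. Then $H(n,-1)$ is zero in bidegrees
$(e,2k)$ and $(e-1,2k+1)$.
\end{proposition}

\begin{proof}
By \eqref{seqA} and the isomorphism in Lemma \ref{sequencesLemma}, it suffices
to prove the same vanishing for the groups $v^2\mu_nH(n-2,b')$ with $b'\leq0$,
and for $H(n-1,n-2)$. Suppose one of them is nonzero in a bidegree $(i,j)$ with
$j\leq2k+1$.

In the first case the shift is $(2n-2,4)$. Lemma \ref{supportLemma} gives
$0\leq r'\leq k-2$ with
\[
i\leq e_{n-2}(r')+2n-2=e_n(r'+1)\leq e-2 .
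\]
In the second case it gives $r\leq k$ with $i\leq e_n(r)-r\leq e-k$, by
\eqref{eEq}. This leaves only the bidegree $(2n-3,3)$ of $H(n-1,n-2)$, when
$k=1$. That group is zero by Lemma \ref{cartanLemma}.
\end{proof}

\section{Eigenmaps}\label{eigenSection}

We now lift each factor of \eqref{minimalPolyEq} to a mapping cone. Put
$\ell=\lfloor n/2\rfloor$.

\begin{theorem}\label{eigenThm}
For $0\leq k\leq\ell$, the part of $\Hom(1,F_n)$ of degree $\lambda_{n,k}$ is
infinite cyclic. Let $\alpha_{n,k}$ be a generator, with $\alpha_{n,0}=\iota$.
For $k\geq1$ and every $a$,
\[
\theta_a\circ(\alpha_{n,k}\otimes c_a)=\pm\,c_a\otimes\alpha_{n-2,k-1}.
\]
\end{theorem}

\begin{proof}
We use induction on $k$, starting from Lemma \ref{iotaLemma}. Let $k\geq1$. The
second triangle in \eqref{skeinEq} and Lemma \ref{dualityLemma}(2) give a long
exact sequence
\[
\cdots\to H(F_n\sigma_a^{-1})\to H(F_n)\xrightarrow{\ \rho\ }\Hom(c_a,F_nc_a)
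\to\cdots,
\]
in which $\rho(f)=f\otimes c_a$. The braid $F_n\sigma_a^{-1}$ is conjugate to
$F_n\sigma_1^{-1}$, so the first group is $H(n,-1)$. By Proposition
\ref{vanishingProp}, $\rho$ is an isomorphism in degree $\lambda_{n,k}$.

By \eqref{cupEq} and Lemma \ref{dualityLemma}(3), the target of $\rho$ is
$\mu_nH(F_{n-2})\oplus v^2\mu_nH(F_{n-2})$. In degree $\lambda_{n,k}$, the
first summand is freely generated by $c_a\otimes\alpha_{n-2,k-1}$. The second
is the part of $H(n-2,0)$ of bidegree $(e_{n-2}(k-1),2k-4)$, which is zero by
Lemma \ref{supportLemma}. Both claims follow.
\end{proof}

\begin{proposition}\label{conesProp}
Let $C_{n,k}=\Cone(\alpha_{n,k}:\lambda_{n,k}1\to F_n)$. Then
\[
C_{n,\ell}\otimes\cdots\otimes C_{n,1}\otimes C_{n,0}\simeq0 .
\]
\end{proposition}

\begin{proof}
For any number $p$ of bottom endpoints, let $\I_k\subset\K^n_p$ be the
triangulated subcategory generated by shifts of diagrams of through degree at
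most $n-2k$. We claim that $C_{n,k}\I_k\subset\I_{k+1}$. It is enough to check
this on a diagram $D$, and we use induction on $k$.

The complex $C_{n,0}$ is equivalent to the quotient of $F_n$ by its term of
degree zero. Every diagram in this quotient contains a turnback, which proves
the case $k=0$. If $k\geq1$, then $D=c_aD'$ for some $a$, where $D'$ has
through degree at most $(n-2)-2(k-1)$. Theorem \ref{eigenThm} gives
\[
C_{n,k}D\simeq\mu_n\,c_a\,C_{n-2,k-1}D',
\]
and the claim follows from the inductive hypothesis. Since $1\in\I_0$ and
$\I_{\ell+1}=0$, the proposition follows.
\end{proof}

The eigenmaps commute, by an Eckmann--Hilton argument of the kind used for
projectors in \cite[section 6]{Ho1}.

\begin{proposition}\label{commuteProp}
We have $F_n\otimes\alpha_{n,k}=\alpha_{n,k}\otimes F_n$ in $\Hom(F_n,F_n^2)$.
\end{proposition}

\begin{proof}
Write $F=F_n$ and $\alpha=\alpha_{n,k}$. The homological degree of $\alpha$ is
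even, so no Koszul signs occur. Since $F$ is invertible, $F\otimes\alpha$ and
$\alpha\otimes F$ generate the same infinite cyclic group. Thus they agree up
to a sign. Composing either one with $\alpha$ gives $\alpha\otimes\alpha$. So
the sign is $+1$ if $\alpha\otimes\alpha$ has infinite order.

Let $D\in\K^n_{n-2k}$ be a product of $k$ cups, and let $F'=F_{n-2k}$. By
Theorem \ref{eigenThm}, an equivalence $FD\simeq\lambda_{n,k}DF'$ takes
$\alpha\otimes D$ to $\pm D\otimes\iota$. Applying it twice takes
$\alpha\otimes\alpha\otimes D$ to $D\otimes\iota\otimes\iota$. This class has
infinite order by Lemmas \ref{dualityLemma}(3) and \ref{iotaLemma}.
\end{proof}

\section{Twist families}\label{familySection}

In this section we return to the variables $t$ and $q=v^{-1}$. With $d=n-2k$,
the product of $\lambda_{n,k}$ and the shift in \eqref{normalizationEq} is
\[
\tau^{(w^2-d^2)/2}v^{w^2-d}=\Lambda_d^{-1}.
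\]
So $\alpha_{n,k}$ induces a map $\Kh(L_{-m})\to\Kh(L_{-m-1})$ of degree
$\Lambda_d^{-1}$.

\subsection{Finite generation and the recurrence}

\begin{theorem}\label{fgThm}
Let $L_{-m_1,\dots,-m_s}$ be obtained from $L$ by inserting left-handed full
twists in $s$ disjoint boxes, crossed by $n_1,\dots,n_s$ strands. Then
\[
\bigoplus_{m_1,\dots,m_s\geq0}\Kh(L_{-m_1,\dots,-m_s};\Z)
\]
is a finitely generated graded module over a polynomial ring over $\Z$ with
$\lfloor n_p/2\rfloor+1$ variables for the $p$-th box. Each of these variables
raises $m_p$ by one, and their bidegrees are the $\Lambda_d^{-1}$ for that box.
\end{theorem}

\begin{proof}
Place complexes $X_p\in\K_{n_p}$ in the boxes, compose them with the complex of
the rest of the diagram, and take homology. The result $\HH(X_1,\dots,X_s)$ is
a finitely generated abelian group, and is a homological functor of each $X_p$.
Maps of even degree placed in different boxes commute.

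Propositions \ref{conesProp} and \ref{commuteProp} verify the hypotheses of
Proposition \ref{fgProp}, and they are unaffected by the shift
\eqref{normalizationEq}. Apply that proposition in the first box with $R=\Z$.
We obtain a homological functor of each of $X_2,\dots,X_s$, with values in
finitely generated modules over a polynomial ring. Apply it again in the second
box, with this ring as $R$, and continue through all the boxes.
\end{proof}

\begin{theorem}\label{evolutionThm}
A single positive integer annihilates the torsion of $\Kh(L_m;\Z)$ for all
$m\in\Z$. There are an integer $m_0$, independent of $G$, and rational
functions $c^\pm_{G,d}\in\Q(t,q)$ such that
\[
P_G(L_m)=\sum_d c^{\pm}_{G,d}\,\Lambda_d^m\qquad\text{whenever }\pm m\geq m_0.
\]
\end{theorem}

\begin{proof}
Let $M=\bigoplus_{m\geq0}\Kh(L_{-m};\Z)$. By Theorem \ref{fgThm} this is a
Noetherian module over $\Z[\alpha_0,\dots,\alpha_\ell]$. Its $\Z$-torsion is a
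finitely generated submodule, so it is annihilated by one positive integer.

The number of summands $\Z$ in each degree is the dimension of $M\otimes\Q$ in
that degree. The number of summands $\Z/p^e$ is the dimension of
\[
(M[p]\cap p^{e-1}M)\,/\,(M[p]\cap p^eM),
\]
where $M[p]$ is the kernel of multiplication by $p$. Each of these is a
finitely generated graded module over a polynomial ring over a field, and only
finitely many are nonzero. Lemma \ref{hilbertLemma}(1) gives the formula for
negative $m$ and cyclic $G$, with a common threshold. The case of a field
follows from the universal coefficient theorem.

For positive $m$, apply this to the mirror image of $L$. By Khovanov's duality
\cite{Kh}, taking the mirror image replaces $P_G(t,q)$ by $P_G(t^{-1},q^{-1})$,
with an extra factor of $t$ when $G$ is a finite cyclic group.
\end{proof}

The same proofs apply to reduced Khovanov homology, with the basepoint outside
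the boxes.

\subsection{The coefficients}

\begin{definition}
Fix a field $\F$, and let $d=n-2k$. The \emph{$d$-th stable homology} of the
twist family is the direct limit along $\alpha_{n,k}$,
\[
\Kh^{(d)}=\varinjlim_m\ \Lambda_d^{m}\,\Kh(L_{-m};\F).
\]
\end{definition}

For $d=n$ the maps are induced by $\iota$. By Rozansky's theorem \cite{Ro1},
$\Kh^{(n)}$ is the homology obtained by placing the Cooper--Krushkal projector
\cite{CKr} in the box.

\begin{theorem}\label{coefficientThm}
Each $\Kh^{(d)}$ is finite dimensional in every bidegree, and its Poincar\'e
series is an expansion of a rational function $P(\Kh^{(d)})$. For all
sufficiently large $m$,
\[
P_\F(L_{-m})=\sum_d\Lambda_d^{-m}\,P(\Kh^{(d)}).
\]
\end{theorem}

\begin{proof}
The homomorphism $\tau^iv^j\mapsto(n-2k)j-i$ takes the value $2(l-k)^2$ on
$\lambda_{n,l}/\lambda_{n,k}$, which is positive for $l\neq k$. The module
$\bigoplus_{m\geq0}\Kh(L_{-m};\F)$ is finitely generated by the proof of
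Theorem \ref{fgThm} with $R=\F$. Now apply Lemma \ref{hilbertLemma}(2).
\end{proof}

\subsection{Some consequences}

\begin{corollary}
Fix $n$, and take $w=n$ in \eqref{LambdaEq}.
\begin{enumerate}
\item For every $G$, the series
$\prod_d(1-\Lambda_dz^n)\sum_{m\geq0}P_G(T(n,m))z^m$ is a polynomial in $z$.
\item One positive integer annihilates the torsion in the Khovanov homology of
the closures of all the positive braids
$\delta_2^{s_2}\delta_3^{s_3}\cdots\delta_n^{s_n}$, $s_r\geq0$. Here $\delta_r$
is the product of the first $r-1$ positive Artin generators, in order. These
closures include all the torus links $T(n,m)$ with $m\geq0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The braid $\delta_r^r$ is the full twist on $r$ strands. For (1), apply Theorem
\ref{evolutionThm} to each residue of $m$ modulo $n$. For (2), fix the residue
of each $s_r$ modulo $r$. This divides the mirror images of the links into
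finitely many families as in Theorem \ref{fgThm}. In each family the torsion
submodule is finitely generated.
\end{proof}

\begin{corollary}
Over any field, and for $m$ sufficiently large, the total dimension of
$\Kh(L_m)$ is a polynomial in $m$ of degree at most $\lfloor n/2\rfloor$, and
its homological width is an affine function of $m$.
\end{corollary}

\begin{proof}
At $t=q=1$ the characteristic polynomial of the recurrence becomes
$(z-1)^{\ell+1}$, which proves the first claim. For the second, order the
monomials $t^iq^j$ lexicographically by $(j-2i,i)$. Leading monomials extend
multiplicatively to rational functions. For large $m$, the nonzero terms
$c^+_{G,d}\Lambda_d^m$ have distinct leading monomials, in an order independent
of $m$. So the largest value of $j-2i$ in $\Kh(L_m)$ is affine in $m$. The same
argument applies to the smallest value.
\end{proof}

The twists in Theorem \ref{fgThm} must have the same handedness.

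\begin{example}
Put $m$ left-handed and $m'$ right-handed twists in two boxes on a two-strand
braid, to get $T(2,2(m'-m)+1)$. Finite generation would make the total rank a
polynomial in $(m,m')$ once both are large. By Example \ref{twoStrandExample}
this rank is $2|m-m'|+O(1)$, which is not a polynomial there.
\end{example}

\subsection{Khovanov--Rozansky homology}
Let $P^N(L)$ be the Poincar\'e polynomial of $\mathfrak{sl}_N$ homology over
$\C$ \cite{KR}. Let $T$ be the Rouquier complex of the full twist, in the
bounded homotopy category of Soergel bimodules for $S_n$ over $\C$. We use
three known results.
\begin{enumerate}
\item For each partition $\nu$ of $n$ there is a homogeneous map
$\alpha_\nu:1\to T$ of even homological degree, and the tensor product of the
cones of all these maps is contractible \cite{EH1}.
\item There is an isomorphism $T\otimes X\cong X\otimes T$, natural in the
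complex $X$ \cite{EH2}.
\item There is an additive monoidal functor from Soergel bimodules to the
category underlying $\mathfrak{sl}_N$ homology which takes Rouquier complexes
to the complexes of braids, up to shift \cite{MV}.
\end{enumerate}

\begin{theorem}\label{KRthm}
There are monomials $\Lambda_\nu$ in $t$ and $q$, indexed by partitions of $n$
and depending only on $\nu$ and $N$, with the following property. For every
twist family on $n$ coherently oriented strands,
$\prod_\nu(1-\Lambda_\nu z)\sum_{m\geq0}P^N(L_m)z^m$ is a polynomial in $z$.
\end{theorem}

\begin{proof}
Let $\alpha=\alpha_\nu$. Since $T$ is invertible, the degree zero automorphisms
of $T$ and $T^2$ are scalars. So (2) gives
$T\otimes\alpha=\kappa\,\alpha\otimes T$ for a scalar $\kappa$.

Suppose that $\kappa\neq1$. Composing with $\alpha$ gives
$\alpha\otimes\alpha=0$. Write the product in (1) as
$X\otimes\Cone(\alpha)\otimes Y$. Then $X\otimes\alpha\otimes Y$ is invertible,
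and by (2) so is $X\otimes T\otimes\alpha\otimes Y$. Their composite is zero,
so $X\otimes Y\simeq0$. We may therefore omit $\alpha$ from (1).

The remaining maps satisfy the hypotheses of Proposition \ref{fgProp}. Apply
it, with Lemma \ref{hilbertLemma}(1), to the functor given by (3) and the rest
of the link diagram. This proves the recurrence for twists of one handedness.
The other follows by taking mirror images.
\end{proof}

\section{Appendix: finiteness lemmas}\label{appendixSection}

\subsection{Modules from eigenmaps}
Let $\K$ be the bounded homotopy category of a graded additive monoidal
category, and let $R$ be a commutative Noetherian graded ring. By a
\emph{homological functor} we mean a functor from $\K$ to graded $R$-modules
which commutes with both shifts and takes exact triangles to long exact
sequences.

\begin{proposition}\label{fgProp}
Let $F\in\K$, and let $\alpha_k:\lambda_k1\to F$, $0\leq k\leq\ell$, be maps,
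where the $\lambda_k$ are shifts of even homological degree. Suppose that
$F\otimes\alpha_k=\alpha_k\otimes F$ for all $k$, and that
$\Cone(\alpha_\ell)\otimes\cdots\otimes\Cone(\alpha_0)\simeq0$. If $\HH$ is a
homological functor with finitely generated values, then
$\bigoplus_{m\geq0}\HH(F^m)$ is a finitely generated module over
$S=R[\alpha_0,\dots,\alpha_\ell]$.
\end{proposition}

\begin{proof}
For $X\in\K$ put $M(X)=\bigoplus_{m\geq0}\HH(F^mX)$, and let $\alpha_k$ act
through $\alpha_k\otimes F^mX$. These operators commute, because
\[
\alpha_k\otimes\alpha_l=(\alpha_k\otimes F)\circ\alpha_l
=(F\otimes\alpha_k)\circ\alpha_l=\alpha_l\otimes\alpha_k .
\]
So $M$ is a homological functor with values in $S$-modules.

Put $X_0=1$ and $X_{k+1}=\Cone(\alpha_k)X_k$. There is an exact sequence of
$S$-modules
\[
\lambda_kM(X_k)\to M(FX_k)\to M(X_{k+1}).
\]
The middle term is the part of $M(X_k)$ with $m\geq1$. The first map is
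multiplication by $\alpha_k$, since $F^m\otimes\alpha_k=\alpha_k\otimes F^m$.

Suppose that $M(X_{k+1})$ is finitely generated. The part of
$M(X_k)/\alpha_kM(X_k)$ with $m\geq1$ embeds in it, so is finitely generated
because $S$ is Noetherian. The part with $m=0$ is $\HH(X_k)$. Thus
$M(X_k)/\alpha_kM(X_k)$ has finitely many homogeneous generators. By induction
on $m$, homogeneous lifts of them generate $M(X_k)$. Since $M(X_{\ell+1})=0$,
descending induction on $k$ shows that $M(X_0)$ is finitely generated.
\end{proof}

\subsection{Hilbert series}

\begin{lemma}\label{hilbertLemma}
Let $\F$ be a field, and let $M=\bigoplus_{m\geq0}M_m$ be a finitely generated
graded module over $\F[\alpha_0,\dots,\alpha_\ell]$. Suppose that each $M_m$ is
bigraded, with Poincar\'e polynomial $P(M_m)$, and that
$\alpha_k:M_m\to M_{m+1}$ has bidegree given by the monomial $\lambda_k$.
\begin{enumerate}
\item The series $\prod_k(1-\lambda_kz)\sum_mP(M_m)z^m$ is a polynomial in $z$.
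If the $\lambda_k$ are distinct, there are rational functions $c_k$ such that
$P(M_m)=\sum_kc_k\lambda_k^m$ for all large $m$.
\item Suppose in addition that some linear function of the bidegree is positive
on all the $\lambda_l/\lambda_k$ with $l\neq k$. Then the direct limit $N_k$ of
the spaces $\lambda_k^{-m}M_m$ along $\alpha_k$ is finite dimensional in each
bidegree, and its Poincar\'e series is an expansion of $c_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the syzygy theorem, $M$ has a finite resolution by graded free modules of
finite rank. Direct limits are exact, so we may assume that $M$ is free on one
generator. Say it lies in $M_e$ and has bidegree $u$. Then
$\sum_mP(M_m)z^m=uz^e/\prod_k(1-\lambda_kz)$. If the $\lambda_k$ are distinct,
partial fractions give the formula in (1) for $m\geq e$, with
\[
c_k=u\lambda_k^{-e}\prod_{l\neq k}(1-\lambda_l/\lambda_k)^{-1}.
\]
The limit $N_k$ is the polynomial ring in the $\alpha_l/\alpha_k$, $l\neq k$,
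shifted by $u\lambda_k^{-e}$. This proves (2).
\end{proof}

\end{document}
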